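\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,a4}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\N}{{\mathbb{N}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\HH}{{\mathbb{H}}}
\newcommand{\OO}{{\mathbb{O}}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\Tr}{{\rm Trace}}
\newcommand{\wt}{\widetilde}

\newtheorem{lemm}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\newtheorem{coro}{Corollary}
\newtheorem{theo}{Theorem}

\newenvironment{demo}{\noindent {\it Proof.--} }{\hfill$\square $\medskip}

\begin{document}

\title{Clustered spectra and heat expansions:\\
hearing rank one symmetric spaces in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Kac \cite{Kac}, Berger \cite{Berger} and McKean and Singer \cite{McK-Si}
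brought the heat expansion into geometry in order to recognize a space,
and first of all a model space, from its eigenvalues. For the Laplacian
on functions, this programme stops at dimension $6$. We will prove that
the real projective space is determined by its spectrum, among all closed
Riemannian manifolds, in every dimension. The same holds for the round
sphere if one uses the spectrum on $1$-forms, and for the complex
projective space among K\"ahler manifolds.

Let us recall where the number $6$ comes from. If $H$ is an operator of
Laplace type on a closed Riemannian manifold $X$ of dimension $d$, then
\[ \Tr (e^{-tH})\sim (4\pi t)^{-d/2}\left(a_0(H)+a_1(H)t+a_2(H)t^2+\cdots
\right)~,\qquad t\to 0^+ ~.\]
We write $H_p$ for the (non-negative) Hodge Laplacian on $p$-forms. The
numbers $a_0(H_0)$ and $a_1(H_0)$ give the volume and the integral of the
scalar curvature $\tau$. In terms of the Weyl tensor $W$ and of the
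trace-free Ricci tensor $E$, we have, for $d\geq 3$,
\begin{equation}\label{equ:weyl}
360\, a_2(H_0)=\int_X \left( 2|W|^2+\frac{2(6-d)}{d-2}|E|^2+c_d\,\tau^2
\right)~,\qquad c_d>0~.
\end{equation}
For $d\geq 7$ this quadratic form is indefinite. The higher coefficients
need not help: for a compact quotient of the product of $S^3$ with
hyperbolic $3$-space, all the $a_l(H_0)$, $l\geq 1$, vanish, as they do
for a flat torus \cite{Patodi}. The local semi-classical trace formulas
are, as Colin de Verdi\`ere explains in \cite{CdV-note}, another form of
the same expansion.

The following results have been obtained from the heat coefficients; see
also the survey \cite{Ze-survey}. Tanno \cite{Tanno73} showed that the
spectrum of $H_0$ determines the round $S^d$ for $d\leq 6$, and $\C P^m$
among K\"ahler manifolds for $m\leq 6$. In higher dimensions he proved a
local result, for metrics close to the round one \cite{Tanno80}. The
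spectrum of $H_1$ detects constant curvature if $d\leq 3$ or
$16\leq d\leq 93$ \cite{Tanno74}. If one is given the spectra in
{\it several} degrees, then constant curvature \cite{Patodi} and Einstein
symmetric spaces \cite{Donnelly} can be recognized in all dimensions.
P.~Li \cite{Li} characterized $\C P^m$ among K\"ahler manifolds by the
spectrum of $H_p$ for even $p>0$, up to a sparse set of pairs $(m,p)$.
We know of no published example of a closed manifold of dimension
$d\geq 7$ which is determined by the spectrum of $H_0$ among all closed
Riemannian manifolds.

We will add a non-local ingredient. The square roots of the eigenvalues
of a compact rank one symmetric space cluster near an arithmetic
progression. By Duistermaat and Guillemin \cite{D-G}, any manifold with
the same spectrum has a periodic geodesic flow. We use this in two ways.
\begin{itemize}
\item The position and the size of the clusters tell us whether the
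closed geodesics are contractible. When they are not, the metric has
constant curvature. This settles the case of the spherical space forms
whose fundamental group has even order.
\item Inside the clusters of $H_1$, we can identify the eigenvalues which
come from exact forms. One spectrum then gives two heat expansions, and
two are enough.
\end{itemize}

The closest earlier work is Zelditch's \cite{Ze-MD}, where periodicity
is used to show that a metric {\it on $\R P^d$} with maximally degenerate
spectrum is standard. Here nothing is assumed about the topology of the
unknown manifold, nor about its exceptional short geodesics, whose
contributions to the trace formula could cancel. We rely on several deep
theorems about manifolds all of whose geodesics are closed; they are
stated in Section \ref{sec:besse}. The geometric argument of Proposition
\ref{prop:antipodal} is essentially that of Lin and Schmidt \cite{L-S}.
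The analysis of clusters and the averaging method are due to Weinstein
\cite{We77} and Colin de Verdi\`ere \cite{CdV79}.

One case resists: we do {\it not} prove that $S^d$, $d\geq 7$, is
determined by its spectrum on functions.

We state the results in Section \ref{sec:results} and collect the tools
in Sections \ref{sec:periodic} to \ref{sec:heat}. The proofs are in
Sections \ref{sec:even} to \ref{sec:kahler}. An Appendix contains the
facts about clusters which we need.

\section{Spectral determination of rank one spaces}\label{sec:results}

All manifolds are smooth, closed and connected, of dimension $d\geq 2$.
Spectra are counted with multiplicities; by Weyl's law, each of the
spectra below determines the dimension and the volume. Given a real
$1$-form $a$ and a real function $V$ on $X$, both smooth, we consider the
magnetic Schr\"odinger operator
\[ H_{a,V}=(d-ia)^\star (d-ia)+V~. \]

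\begin{theo}\label{theo:even}
Let $Y=S^d/\Gamma$, $d\geq 4$, be a spherical space form of curvature $1$
with $|\Gamma|$ even. If an operator $H_{a,V}$ on a Riemannian manifold
$X$ has the same spectrum as the Laplacian $H_0$ of $Y$, then $X$ has
constant curvature $1$, the form $a$ is exact and $V=0$.
\end{theo}

\begin{coro}\label{coro:rp}
The following spaces are determined up to isometry, among all closed
Riemannian manifolds, by the spectrum of the Laplacian on functions:
\begin{enumerate}
\item the real projective spaces $\R P^d$, for all $d\geq 2$;
\item the quotients of $S^{2m-1}\subset \C^m$ by the group of $q$-th roots
of unity, for all $m\geq 2$ and all even $q$.
\end{enumerate}
\end{coro}

\begin{theo}\label{theo:forms}
Let $Y$ be a Riemannian manifold whose universal cover is a round sphere,
a quaternionic projective space $\HH P^m$ or the Cayley plane $\OO P^2$.
If $X$ has the same spectrum on $1$-forms as $Y$, then the universal
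covers of $X$ and $Y$ are isometric.

In particular, in every dimension, $S^d$, $\HH P^m$ and $\OO P^2$ are
determined up to isometry by their spectrum on $1$-forms.
\end{theo}

The last assertion follows from the first one by comparing volumes.

\begin{theo}\label{theo:kahler}
Let $d=2m\geq 4$ and $0\leq p\leq d$, with $d(d-1)\neq 6p(d-p)$. A
K\"ahler manifold with the same spectrum on $p$-forms as $\C P^m$, with
its Fubini--Study metric, is holomorphically isometric to it. In
particular, this holds for the spectrum on functions, for all $m\geq 2$.
\end{theo}

\begin{rem}
The new cases in Theorem \ref{theo:kahler} are $p=0$ and $p$ odd. The
excluded pairs $(m,p)=(3,1),(3,5),(48,20),(48,76),\dots$ are those for
which $a_1(H_p)$ vanishes for every metric.
\end{rem}

\section{Periodicity of the geodesic flow}\label{sec:periodic}

Let $H$ be $H_{a,V}$ or $H_p$. It is the sum of an endomorphism and of
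$\nabla^\star\nabla$, for a unitary connection $\nabla$. We put
$\sqrt H=|H|^{1/2}$ and $U(t)=\exp (-it\sqrt H)$. We identify vectors and
covectors, and we denote by $\phi_t$ the geodesic flow on the unit bundle
$SX$, which is connected. Pseudo-differential operators ($\Psi$DO's) are
always classical. We use two standard facts (\cite{D-G}; see \cite{J-S}
for Egorov's theorem on bundles).
\begin{itemize}
\item {\it Egorov's theorem.} If $A$ is a $\Psi$DO of order $0$, so is
$U(-t)AU(t)$. Its principal symbol at $\xi$ is that of $A$ at
$\phi_t\xi$, brought back by parallel transport.
\item If $\phi_T=\Id$, then $U(T)$ is a $\Psi$DO of order $0$ with
principal symbol
\begin{equation}\label{equ:symbol}
 i^{-\sigma}\,{\rm Hol}(\xi)~.
\end{equation}
Here ${\rm Hol}(\xi)$ is the holonomy of $\nabla$ along the closed
geodesic of length $T$ issued from $\xi$. The Maslov index $\sigma$ is
the number of conjugate points in $]0,T]$, counted with multiplicities;
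it does not depend on $\xi$.
\end{itemize}

We say that a spectrum $(\lambda_k)$ is {\it $T$-clustered} if
$\exp(-iT\sqrt{\lambda_k})$ has a limit $c$ as $k\to\infty$. This means
that $U(T)-c$ is compact.

\begin{lemm}\label{lemm:periodic}
The spectrum of $H$ is $T$-clustered, with limit $c$, if and only if
$\phi_T=\Id$ and the symbol (\ref{equ:symbol}) is the constant $c$.
If the spectrum of $H_{a,V}$ is $T$-clustered and $\phi_{T/j}=\Id$ for an
integer $j\geq 1$, then it is $T/j$-clustered.
\end{lemm}

\begin{demo}
Assume that $U(T)-c$ is compact. If $A$ has a scalar principal symbol
$f$, then $U(-T)AU(T)-A$ is compact, hence $f\circ\phi_T=f$. So
$\phi_T=\Id$. The first assertion follows, because a $\Psi$DO of order
$0$ is compact exactly when its principal symbol vanishes. In the second
one, the symbol of $U(T/j)$ is a continuous $j$-th root of $c$, hence a
constant.
\end{demo}

\section{Manifolds with a periodic geodesic flow}\label{sec:besse}

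\subsection{Known results}

We denote by $\wt X$ the universal cover of $X$.
\begin{description}
\item[(A)] If the geodesic flow of $X$ is periodic, then $\pi_1(X)$ is
finite and $\wt X$ has the integral cohomology ring of a sphere, of some
$\C P^m$ or $\HH P^m$, or of $\OO P^2$. This is the Bott--Samelson
theorem \cite{Besse}, in the form given in \cite{FLS}.
\item[(B)] If $X$ is homeomorphic to $S^d$, $d\geq 4$, and all its
geodesics are closed, then they all have the same least period
(Radeschi and Wilking \cite{R-W}).
\item[(C)] If $X$ is homeomorphic to $S^d$ and all its geodesics have
least period $\ell$, then $\vol (X)=(\ell/2\pi)^d\,\vol (S^d)$
(Weinstein \cite{We74} for even $d$, Yang \cite{Yang} for odd $d$).
\item[(D)] If $X$ has injectivity radius $r$, then
$\vol (X)\geq (r/\pi)^d\,\vol(S^d)$, with equality only for a round
sphere (Berger and Kazdan, see \cite{Berger80}).
\end{description}
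We also recall that a closed simply connected manifold with the integral
cohomology of a sphere is homeomorphic to it.

\subsection{The return involution}

Assume that $\phi_T=\Id$ on $SX$. The time $T$ map of the geodesic flow
of $\wt X$ is then a deck transformation of the connected Galois cover
$S\wt X\to SX$. Hence there is an element $\theta\in\pi_1(X)$ with
\begin{equation}\label{equ:theta}
 \phi_T=d\theta \quad \hbox{on } S\wt X~.
\end{equation}
The map $\iota:\xi\mapsto-\xi$ commutes with $d\theta$ and conjugates
$\phi_T$ to $\phi_{-T}$. Therefore $\theta^2=1$, and $\phi_{2T}=\Id$ on
$S\wt X$.

\begin{lemm}\label{lemm:parity}
If $\theta=1$, the Maslov index $\sigma$ is even.
\end{lemm}

\begin{demo}
Let $J(t)$ be the matrix, in a parallel frame, of the normal Jacobi
fields with $J(0)=0$ and $J'(0)=\Id$. At a conjugate point, $\det J$
vanishes to an order equal to the multiplicity. Its sign just after
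$t=T$ is thus $(-1)^\sigma$. Since Jacobi fields are $T$-periodic, this
sign is also the determinant of the Riemannian holonomy. That determinant
is $1$, because the geodesic is contractible.
\end{demo}

\begin{prop}\label{prop:antipodal}
Assume that $d\geq 4$, that $T=\pi$ is the least period of the geodesic
flow of $X$, and that $\theta\neq 1$. Then $\wt X$ is the round sphere of
radius $1$ and $\theta$ is the antipodal map.
\end{prop}

\begin{demo}
By (\ref{equ:theta}), $d\theta$ is isotopic to the identity of $S\wt X$.
By the Gysin sequence, $H^k(\wt X,\Q)$ injects into $H^k(S\wt X,\Q)$ for
$k<d$. So $\theta$ acts trivially in these degrees. If $\wt X$ were not a
cohomology sphere, then by (A) its cohomology would be generated by one
class of even degree less than $d$. The Lefschetz number of $\theta$
would be positive, whereas $\theta$ has no fixed point. Hence $\wt X$ is
homeomorphic to $S^d$.

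By (B), all the geodesics of $\wt X$ have the same least period $\ell$.
It is a multiple of $\pi$, it divides $2\pi$, and it is not $\pi$. So
$\ell=2\pi$, and $\vol(\wt X)=\vol(S^d)$ by (C).

The energy is a Morse--Bott function on the free loop space $\Lambda$ of
$\wt X$. If $\Lambda^0$ is the set of constant loops, we have
$\pi_{d-1}(\Lambda,\Lambda^0)\simeq\pi_d(\wt X)\neq 0$. Hence some
non-constant closed geodesic has index at most $d-1$. This geodesic has
at most $d-1$ conjugate points in $]0,2\pi[$. As the Maslov index is
constant, the same is true for every geodesic. Now all the geodesics
issued from a point $x$ meet at $\theta x$ at time $\pi$, which is
therefore conjugate with multiplicity $d-1$. There is thus no conjugate
point in $]0,\pi[$.

Let $\Sigma$ be the sphere obtained from the closed ball of radius $\pi$
in $T_x\wt X$ by collapsing its boundary to a point. The map $\exp_x$
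induces a local homeomorphism $\Sigma\to\wt X$. At the collapsed point,
this follows from
\[ \exp_x(t\xi)=\exp_{\theta x}\left((t-\pi)\,d\theta(\xi)\right)~.\]
Since $\wt X$ is simply connected, this map is a homeomorphism. The
injectivity radius of $\wt X$ is thus $\pi$, and we conclude by (D).
\end{demo}

\section{Explicit heat coefficients}\label{sec:heat}

Let $R$ be the curvature tensor, with $R_{1212}=1$ on the unit sphere. We
put
\[ I_0=\int_X \left(2|R|^2-2|\Ric|^2+5\tau^2\right)~,\qquad
 I_1=\int_X \left(|R|^2-6|\Ric|^2+2\tau^2\right)~,\]
\[ I_2=\int_X \left(|R|^2-4|\Ric|^2+\tau^2\right)~.\]
Patodi's formulas \cite{Patodi} are
\begin{equation}\label{equ:a1}
a_1(H_p)=\left[\frac16\binom dp-\binom{d-2}{p-1}\right]\int_X\tau~,
\end{equation}
\begin{equation}\label{equ:a2}
a_2(H_p)=\binom dp\frac{I_0}{360}-\binom{d-2}{p-1}\frac{I_1}{12}
+\binom{d-4}{p-2}\frac{I_2}{2}~.
\end{equation}
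The bracket in (\ref{equ:a1}) vanishes if and only if $d(d-1)=6p(d-p)$.
For an electric potential, we have \cite{Gilkey}
\begin{equation}\label{equ:pot}
a_1(H_{0,V})=\int_X\left(\frac\tau6-V\right)~,\qquad
a_2(H_{0,V})=\frac{I_0}{360}+\int_X\left(\frac{V^2}2-\frac{\tau V}6\right)~.
\end{equation}

We need $a_3$ only for Einstein metrics, $\Ric=\kappa g$. Let
\[ K_0=\int_X|\nabla R|^2~,\qu\kern0pt\quad
 K_1=\int_X R_{ijkl}R_{klmn}R_{mnij}~,\quad
 K_2=\int_X R_{ijab}R_{jkbc}R_{kica}~.\]
We write $\equiv$ for equality modulo linear combinations of $\vol(X)$
and $\int|R|^2$ whose coefficients depend only on $d$ and $\kappa$.
Lichnerowicz's identity reads $K_0\equiv K_1+4K_2$, and the formulas of
Sakai and Gilkey \cite{Sakai,Gilkey} become
\begin{equation}\label{equ:a3}
\begin{aligned}
 7!\,a_3(H_0)&\equiv-3K_0+\tfrac{44}9K_1+\tfrac{80}9K_2
 \equiv-\tfrac19(7K_0-24K_1)~,\\
 360\left(a_3(H_1)-d\,a_3(H_0)\right)&\equiv 4K_0-6K_1-12K_2
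 \equiv K_0-3K_1~.
\end{aligned}
\end{equation}

\section{Space forms of even order}\label{sec:even}

We prove Theorem \ref{theo:even}. Put $\rho=(d-1)/2$.

\subsection{The period and the Maslov index}

The group $\Gamma$ contains an involution without fixed point, which is
$-\Id$. So $Y$ is a quotient of $\R P^d$, and its eigenvalues have the
form $x^2-\rho^2$ with $x\in\rho+2\N$. The common spectrum is
$\pi$-clustered, with limit $i^{-(d-1)}$. By Lemma \ref{lemm:periodic},
$\phi_\pi=\Id$ on $SX$.

The least period of the flow of $X$ is $\pi$. Indeed, if it is $\pi/j$,
Lemma \ref{lemm:periodic} shows that $\pi/j$ is also a period of the flow
of $Y$. By (\ref{equ:theta}), all the geodesics of $S^d$ issued from a
point meet at time $\pi/j$, so $j=1$.

For every closed geodesic $\gamma$ of length $\pi$ in $X$, Lemma
\ref{lemm:periodic} also gives
\[ i^{-\sigma}\exp\Big(i\int_\gamma a\Big)=i^{-(d-1)}~.\]
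The integral is a continuous function on $SX$, so it is constant. It is
odd under $\iota$, so it is zero. We get
\begin{equation}\label{equ:xray}
\int_\gamma a=0~,\qquad \sigma=d-1 \pmod 4~.
\end{equation}

\subsection{The closed geodesics are not contractible}

Assume, for a contradiction, that $\theta=1$. By Lemma \ref{lemm:parity}
and (\ref{equ:xray}), $d$ is odd. By (A), $\wt X$ is homeomorphic to a
sphere. By (B), all its geodesics have least period $\pi$. By (C),
$\vol(\wt X)=2^{-d}\vol(S^d)$. If $r=|\pi_1(X)|$, the equality of the
volumes of $X$ and $Y$ gives
\begin{equation}\label{equ:order}
 |\Gamma|=2^d\,r~.
\end{equation}
This is already absurd for $Y=\R P^d$. In general we count the
eigenvalues in the clusters.

By Lemma \ref{lemm:cluster} (iii) of the Appendix, there is a polynomial
$P_X$ with the following property: for large $x\in\rho+2\N$, the lift of
$H_{a,V}$ to $\wt X$ has $P_X(x)$ eigenvalues whose square root is close
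to $x$. The corresponding polynomial for $\R P^d$ is
\[ P(\rho+k)=\binom{k+d}{d}-\binom{k+d-2}{d}~,\qquad P(\rho)=1~.\]
We apply Lemma \ref{lemm:cluster} (ii) to the covers $\wt X\to X$ and
$\R P^d\to Y$. Since the two operators downstairs are isospectral, the
series
\[ \sum_{x\in\rho+2\N}\left(\frac1rP_X(x)-\frac{2}{|\Gamma|}P(x)\right)
x^{-s} \]
extends to an entire function of $s$. A non-zero polynomial of degree $n$
would produce a pole at $s=n+1$. With (\ref{equ:order}), we obtain
\[ P_X=2^{1-d}P~.\]
The polynomial $k\mapsto P_X(\rho+2k)$ takes integer values at all large
integers, hence at all integers. But its value at $0$ is $2^{1-d}$. This
is the contradiction.

\subsection{End of the proof}

By Proposition \ref{prop:antipodal}, $X$ is a quotient of the round $S^d$
by a group which contains $-\Id$. The lift of $a$ to $S^d$ is invariant
by $-\Id$, and its integral on every great circle vanishes, by
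(\ref{equ:xray}). On any great $2$-sphere, $da$ is thus the product of
the area form by an odd function whose integral on every hemisphere is
zero. Such a function vanishes: by the Funk--Hecke formula, integration
on hemispheres multiplies the harmonics of degree $l$ by $2\pi$ times the
integral over $[0,1]$ of the $l$-th Legendre polynomial, and this is not
zero for odd $l$.

Hence $da=0$. Since $\pi_1(X)$ is finite, $a$ is exact, and $H_{a,V}$ is
conjugate to $H_{0,V}$. The formulas (\ref{equ:pot}) give $\int V=0$ and
then $\int V^2=0$. This proves Theorem \ref{theo:even}.

\subsection{Proof of Corollary \ref{coro:rp}}

Let $X$ be isospectral to one of the listed spaces $S^d/\Gamma$. It is
connected, because $0$ is a simple eigenvalue. It has constant curvature
$1$, by Theorem \ref{theo:even} if $d\geq4$ and by \cite{Tanno73} if
$d\leq 3$. So $X=S^d/\Gamma'$ with $|\Gamma'|=|\Gamma|$. If this order is
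$2$, then $\Gamma'=\{\pm\Id\}$.

Let the order be $q\geq 4$, with $d=2m-1$. The multiplicity of the
eigenvalue $2(d+1)$ shows that the space of $\Gamma'$-invariant quadratic
forms on $\R^{2m}$ has dimension $m^2$. Choose $\gamma\neq\pm\Id$ in
$\Gamma'$. As the action is free, $\gamma$ has no real eigenvalue. If its
rotation angles in $]0,\pi[$ have multiplicities $m_i$, it preserves a
space of quadratic forms of dimension $\sum m_i^2$. Hence it has a single
angle: it is a scalar for some orthogonal complex structure, and
$\Gamma'$ preserves all the Hermitian forms. The Hermitian matrices
generate $M_m(\C)$ as a real algebra. So $\Gamma'$ consists of complex
scalars, and it is the group of $q$-th roots of unity.

\section{The spectrum on functions from the spectrum on 1-forms}
\label{sec:separation}

In this section, $X$ and $Y$ are as in Theorem \ref{theo:forms} and
$d\geq4$. We normalize the least sectional curvature of $Y$ to be $1$.
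Let $u=0,1,3,7$ for the sphere, $\C P^m$, $\HH P^m$ ($m\geq2$) and
$\OO P^2$ respectively. We put
\begin{equation}\label{equ:rho}
 \rho=\frac{d-1+u}{2}~,\qquad \kappa=d-1+3u~.
\end{equation}
Each of these spaces satisfies $\Ric=\kappa g$, and its eigenvalues on
functions have the form $x^2-\rho^2$ with $x\in\rho+\N$. Our goal is

\begin{prop}\label{prop:separation}
The spectra of $X$ and $Y$ on functions coincide after removing finitely
many eigenvalues from each of them.
\end{prop}

\subsection{The spectrum of the model}

\begin{lemm}\label{lemm:model}
The eigenvalues of $H_1$ on the co-exact forms of $Y$ have the form
$x^2-q$, where $x\in\rho+\N$ and $q$ belongs to a finite set $F$ which
does not contain $\rho^2$. For the sphere, $F=\{\rho^2-(d-2)\}$.
\end{lemm}

\begin{demo}
We may assume that $Y=G/K$ is simply connected, $G$ being the identity
component of the isometry group. Then $H_1$ is the Casimir operator of
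$G$. Let $\mathfrak p$ be the tangent space at the origin,
$v\in\mathfrak p$ a unit vector and $M\subset K$ its stabilizer. We use
the complexified Iwasawa decomposition
$\mathfrak g_\C=\mathfrak k_\C\oplus\C v\oplus\mathfrak n$.

If $L$ is an irreducible $G$-module, the space $L^{\mathfrak n}$ of
$\mathfrak n$-invariants is an irreducible $M$-module which generates $L$
under $K$. The element $v$ acts on it by $ik$, and $k\in\N$ because
$\exp(2\pi v)=1$. The Casimir eigenvalue of $L$ is
$(k+\rho)^2-\rho^2+c$, where $c$ is the Casimir eigenvalue of $M$ on
$L^{\mathfrak n}$. Moreover, restriction is an injection
\[ {\rm Hom}_K(L,\mathfrak p_\C)\hookrightarrow
 {\rm Hom}_M(L^{\mathfrak n},\mathfrak p_\C)~.\]

The group $M$ is $SO(d-1)$, $Sp(1)Sp(m-1)$ or ${\rm Spin}(7)$. It is
connected, and its fixed space in $\mathfrak p$ is $\R v$. Suppose that
$L$ occurs in the $1$-forms. If $L^{\mathfrak n}$ is not trivial, then
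$c$ belongs to a finite set of positive numbers, which is $\{d-2\}$ for
the sphere. If $L^{\mathfrak n}$ is trivial, then $L$ occurs only once.
By the Cartan--Helgason theorem it also occurs in the functions, so this
one copy consists of exact forms.
\end{demo}

\begin{rem}
This lemma fails for $\C P^m$, where $df$ and $Jdf$ have the same
eigenvalue. This is why $\C P^m$ does not appear in Theorem
\ref{theo:forms}.
\end{rem}

\subsection{Two projectors}

By Lemma \ref{lemm:model}, the spectrum of $H_1$ on $X$ is
$2\pi$-clustered. So $\phi_{2\pi}=\Id$ on $SX$, the manifold $\wt X$ is
compact, and $T=4\pi$ is a period of its geodesic flow.

Let $N$ and $Q=N^2-H_1$ be the operators on $X$ given by Lemma
\ref{lemm:cluster} for this $T$. They are real functions of $H_1$. On the
eigenspace of a large eigenvalue $x^2-q$, we have $N=x$ and $Q=q$. Thus
$Q$ is a self-adjoint $\Psi$DO of order $0$ with finite spectrum, and its
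spectral projectors, being polynomials in $Q$, are $\Psi$DO's. We compare
\begin{itemize}
\item the projector $\Pi_1$ onto $\ker(Q-\rho^2)$;
\item the projector $\Pi_0=dH_0^{-1}d^\star$ onto the exact forms.
\end{itemize}
Both commute with $H_1$. The principal symbol of $\Pi_0$ at $\xi$ is the
projector onto the line $\C\xi$. The symbol of $Q$ acts on that line by a
scalar which is continuous and takes its values in $F\cup\{\rho^2\}$.
This scalar is a constant $q_0$. The self-adjoint operator $(Q-q_0)\Pi_0$
is compact and has finite spectrum, so it has finite rank. We have to
show that $q_0=\rho^2$.

Let $\zeta_i(s)=\Tr(\Pi_iN^{-s})$. Modulo entire functions, we have
\begin{equation}\label{equ:zeta}
 \zeta_0(s)=\sum_k\left(\lambda_k(X)+q_0\right)^{-s/2}~,\qquad
 \zeta_1(s)=\sum_k\left(\lambda_k(Y)+\rho^2\right)^{-s/2}~,
\end{equation}
where the sums run over the large eigenvalues on {\it functions}. For
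$\zeta_1$, this follows from the isospectrality and Lemma
\ref{lemm:model}. The poles of these functions are simple and lie in
$d-2\N$. For $l<d/2$, the residues at $d-2l$ are the products of one and
the same non-zero constant by $a_l(H_0^X+q_0)$ and $a_l(H_0^Y+\rho^2)$.

The residue of $\zeta_1$ at $s=d$ is also proportional to the rank of the
symbol of $\Pi_1$. Since $\vol(X)=\vol(Y)$, this rank is $1$.

\subsection{Intertwining the two projectors}

\begin{lemm}\label{lemm:zeta}
The function $\zeta_0-\zeta_1$ is entire.
\end{lemm}

\begin{demo}
We work on $\wt X$, with the operators $\wt N$, $\wt Q$ and $\wt\Pi_0$.
The essential spectrum of $\wt Q$ is that of $Q$. Let $\wt\Pi_1$ be the
Riesz projector of $\wt Q$ for a small circle around $\rho^2$ which
avoids the spectrum. It is a $\Psi$DO, it commutes with $\pi_1(X)$, and
its restriction to the invariant forms is $\Pi_1$. By Lemma
\ref{lemm:cluster} (ii), it is enough to prove the statement for
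$\wt\zeta_i(s)=\Tr(\wt\Pi_i\wt N^{-s})$.

The range of the principal symbol of $\wt\Pi_1$ is a complex line bundle
${\cal L}$ over $S\wt X$. {\it This bundle is trivial.} Indeed,
$\wt\Pi_1$ commutes with complex conjugation, so that
$\iota^\star{\cal L}=\overline{\cal L}$. Since $d\geq4$, the Gysin
sequence gives $H^2(S\wt X,\Z)=H^2(\wt X,\Z)$. The map $\iota$ acts
trivially on this group, and the group has no torsion because $\wt X$ is
simply connected. Hence $c_1({\cal L})=0$.

By Egorov's theorem, ${\cal L}$ is invariant under parallel transport
along the geodesic flow. The holonomy over the time $T$ is a scalar, by
Lemma \ref{lemm:periodic}, and it fixes $\xi$; so it is the identity. Let
$e$ be a smooth unit section of ${\cal L}$. Its covariant derivative
along the flow is $ibe$, with $b$ real. The average of $b$ over $[0,T]$
along an orbit belongs to $(2\pi/T)\Z$, so it is a constant $j$. The flow
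being a circle action, $b-j$ is the derivative along the flow of a smooth
real function. After changing the phase of $e$, we have $b=j$.

Let $A_0=\wt\Pi_1A_0\wt\Pi_0$ be a $\Psi$DO of order $0$ whose principal
symbol sends $\xi$ to $e(\xi)$. The operator $\wt N$ differs from the
square root of the Laplacian by a $\Psi$DO of order $-1$, so Egorov's
theorem holds for $\wt N$. Therefore
\[ A=\frac1T\int_0^T e^{-ijt}\,e^{it\wt N}A_0\,e^{-it\wt N}\,dt \]
has the same principal symbol as $A_0$. It is thus a Fredholm operator
from the range of $\wt\Pi_0$ to the range of $\wt\Pi_1$. Since
$e^{iT\wt N}$ is a scalar, we have $\wt NA=A(\wt N+j)$. It follows that,
for large $x$, the multiplicity of $x$ for $\wt N$ in the range of
$\wt\Pi_0$ equals that of $x+j$ in the range of $\wt\Pi_1$.

Expanding $(x-j)^{-s}$, we see that
\[ \wt\zeta_0(s)-\wt\zeta_1(s)-js\,\wt\zeta_1(s+1) \]
is holomorphic for $\Re s>d-2$. By (\ref{equ:zeta}), neither
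$\wt\zeta_0$ nor $\wt\zeta_1$ has a pole at $d-1$, while $\wt\zeta_1$ has
one at $d$. Hence $j=0$, and the two multiplicities agree for large $x$.
\end{demo}

\subsection{Proof of Proposition \ref{prop:separation}}

By Lemma \ref{lemm:zeta}, we have
\begin{equation}\label{equ:shift}
 a_l(H_0^X)=a_l(H_0^Y+\rho^2-q_0)\qquad\hbox{for } l<d/2~.
\end{equation}
If $d\neq6$, formula (\ref{equ:a1}) for $p=1$ gives
$\int_X\tau=\int_Y\tau$. Then (\ref{equ:shift}) for $l=1$ gives
$q_0=\rho^2$.

If $d=6$, then $Y$ is covered by $S^6$, and the only other possibility is
$q_0=\rho^2-4$. The coefficients $a_0,a_1,a_2$ of $H_0^Y$, divided by the
volume, are $1,5,12$, and
\[ e^{-4t}(1+5t+12t^2)=1+t+O(t^3)~.\]
We would have $a_1(H_0^X)>0$ and $a_2(H_0^X)=0$. By (\ref{equ:weyl}), the
second relation forces $\tau=0$, which contradicts the first one.

So $q_0=\rho^2$ in all cases. The symbols of $\Pi_0$ and $\Pi_1$ both
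have rank $1$, hence they are equal. Two commuting orthogonal projectors
with compact difference differ by an operator of finite rank. The
proposition follows.

\section{Curvature from the two heat expansions}\label{sec:curvature}

We prove Theorem \ref{theo:forms}. For a Riemannian invariant $I$, we
write $\delta I=I(X)-I(Y)$.

If $d=2$ or $3$, then $360\,a_2(H_1)$ equals $12\int\tau^2$ or
$\int(78|E|^2+5\tau^2)$. The result follows from (\ref{equ:a1}) and the
Cauchy--Schwarz inequality, as in \cite{Tanno74}.

From now on $d\geq4$. By Proposition \ref{prop:separation}, the
difference of the heat traces on functions tends to an integer as
$t\to0^+$. Hence $\delta a_l(H_0)=0$ for $l<d/2$. In particular
$\delta\int\tau=0$, and the Cauchy--Schwarz inequality shows that the
second of the two numbers
\[ \alpha=\int_X|E|^2~,\qquad \beta=\delta\int\tau^2 \]
is, like the first, non-negative. We have
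$\delta\int|\Ric|^2=\alpha+\beta/d$.

\subsection{The case $d=4$}

We check that $\delta a_2(H_0)=0$ in this case too. Let
$\epsilon=\chi(X)-\chi(Y)$. By (A) we have $\chi(X)\leq3$, so
$\epsilon\leq2$. The Gauss--Bonnet formula $I_2=32\pi^2\chi$ turns the
equation $\delta a_2(H_1)=0$ into
\[ 84\alpha+3\beta=704\pi^2\epsilon~.\]
In particular $\epsilon\geq0$. It also gives
\[ 360\,\delta a_2(H_0)=64\pi^2\epsilon+6\alpha+\tfrac92\beta~,\]
a number which lies between $0$ and $1120\pi^2\epsilon\leq2240\pi^2$. On
the other hand, $(4\pi)^{-2}\delta a_2(H_0)$ is an integer, so this
number is a multiple of $5760\pi^2$. It is therefore zero.

\subsection{The metric is Einstein}

We now have $\delta a_2(H_0)=\delta a_2(H_1)=0$ for all $d\geq4$. By
(\ref{equ:a2}), $\delta I_0=\delta I_1=0$, hence
\[ 0=\delta(I_0-2I_1)=10\left(\alpha+\frac\beta d\right)+\beta~.\]
So $\alpha=\beta=0$: the manifold $X$ is Einstein, with the same constant
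$\kappa$ as $Y$, and $\delta\int|R|^2=0$. If $Y$ has constant curvature,
it follows that the Weyl tensor of $X$ vanishes, and $X$ has the same
constant curvature.

\subsection{The quaternionic and Cayley cases}

Here $d\geq8$, so that $\delta a_3(H_0)=\delta a_3(H_1)=0$. The two
linear forms in $(K_0,K_1)$ which appear in (\ref{equ:a3}) are
independent. Hence $\delta K_0=0$, and $X$ is locally symmetric. Since
its geodesics are closed, $\wt X$ has rank one. It is homothetic to one
of the four models, with a parameter $u'\in\{0,1,3,7\}$. The ratio of the
homothety is rational, because $4\pi$ is a period of the flow.

Let $\rho_X$ be the constant $\rho$ of that model, rescaled accordingly.
A large eigenvalue of $X$ on functions can be written both as
$y^2-\rho_X^2$ and as $x^2-\rho^2$, where $x$ and $y$ are rational
numbers with bounded denominators. As $x-y\to0$, we get $x=y$ and
$\rho_X=\rho$. The scale invariant ratio $\rho^2/\kappa$ is thus the same
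for $u$ and $u'$. If $u\neq u'$, then by (\ref{equ:rho}) this means that
$D=d-1$ satisfies
\[ D^2=D(u+u')+3uu'~.\]
If one of the two parameters is $7$, then $D=15$ and the other one would
be $10/3$. Otherwise $u=3$ and $D\geq7$, and the equation is $D=3$ for
$u'=0$, or $D^2=4D+9$ for $u'=1$. All of these are impossible. So $u=u'$,
and the equality of the Einstein constants fixes the scale. This proves
Theorem \ref{theo:forms}.

\section{The K\"ahler case}\label{sec:kahler}

We prove Theorem \ref{theo:kahler}. We normalize $Y=\C P^m$ to have
holomorphic curvature $4$. Its geodesics close at time $\pi$, with a
holonomy whose square is the identity. By Lemma \ref{lemm:periodic}, the
spectrum of $H_p$ is $2\pi$-clustered, and the geodesic flow of the
isospectral K\"ahler manifold $(X,\omega)$ is periodic.

By (A), $\wt X$ is a compact K\"ahler manifold, and its cohomology ring
can only be $\Z[h]/(h^{m+1})$ with $h$ of degree $2$. A deck
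transformation fixes the K\"ahler class, so its Lefschetz number is
$m+1$. Hence $X=\wt X$.

Let us choose the sign of $h$ so that $[\omega]=sh$ with $s>0$, and write
$c_1(X)=rh$. We have
\[ \vol(X)=\frac{s^m}{m!}~,\qquad
 \int_X\tau=\frac{4\pi\,r\,s^{m-1}}{(m-1)!}~.\]
By (\ref{equ:a1}) and the assumption on $(d,p)$, both numbers are the
same as for $\C P^m$. Hence $s=\pi$ and $r=m+1$. The class $h$ is the
Chern class of an ample line bundle. The theorem of Kobayashi and Ochiai
\cite{K-O} says that a compact complex manifold of dimension $m$, whose
first Chern class is $m+1$ times such a class, is biholomorphic to
$\C P^m$. So we may take $X=\C P^m$, with $\omega$ in the Fubini--Study
class.

The integrals $\int(\tau^2-2|\Ric|^2)$ and $I_2$ are universal multiples
of $c_1^2\,[\omega]^{m-2}$ and $c_2\,[\omega]^{m-2}$ \cite{Calabi}.
Therefore
\[ \delta\int|\Ric|^2=\frac12\,\delta\int\tau^2~,\qquad
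 \delta\int|R|^2=\delta\int\tau^2~.\]
It follows that $\delta I_1=\delta I_2=0$, and (\ref{equ:a2}) becomes
\[ 0=\delta a_2(H_p)=\frac1{60}\binom dp\,\delta\int\tau^2~.\]
So $\tau$ is constant. The Ricci form is then harmonic, hence a multiple
of $\omega$. By the uniqueness of K\"ahler--Einstein metrics \cite{B-M},
$\omega$ is the image of the Fubini--Study form by an automorphism. This
proves Theorem \ref{theo:kahler}.

\section*{Appendix: clusters and finite covers (after Weinstein and Colin
de Verdi\`ere)}

Let $H$ be as in Section \ref{sec:periodic}, with a $T$-clustered
spectrum and limit $c$. The positive numbers $x$ such that $e^{-iTx}=c$
form an arithmetic progression. We define $N=n(H)$, where $n(\lambda)$ is
the term of this progression closest to $|\lambda|^{1/2}$ (the smaller
one in case of a tie). Parts (i) and (iii) of the following lemma come
from \cite{We77,CdV79}.

\begin{lemm}\label{lemm:cluster}
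\begin{enumerate}
\item[(i)] The operator $N-\sqrt H$ is a $\Psi$DO of order $-1$. Hence
$Q=N^2-H$ is a $\Psi$DO of order $0$.
\item[(ii)] Let $X'\to X$ be a Galois cover with finite group $G$, such
that $\phi_T=\Id$ on $SX'$. The spectrum of the lift of $H$ is
$T$-clustered with limit $c$; let $N'$ be the associated operator. If
$A'$ is a $\Psi$DO on $X'$ which commutes with $G$, and $A$ is its
restriction to the invariant sections, then
\[ \Tr(A'N'^{-s})-|G|\,\Tr(AN^{-s}) \]
extends to an entire function of $s$.
\item[(iii)] If every geodesic of $X$ has least period $T$, the
multiplicity of $x$ as an eigenvalue of $N$ is given, for all large $x$
in the progression, by a polynomial in $x$.
\end{enumerate}
\end{lemm}

\begin{demo}
(i) By Lemma \ref{lemm:periodic}, $c^{-1}U(T)=1+S$, where $S$ is a
$\Psi$DO of order $-1$. Up to a smoothing operator of finite rank, we
have
\[ \sqrt H-N=\frac iT\log(1+S)~.\]
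After $2k-1$ terms, the remainder of the series of the logarithm has the
form $S^kBS^k$ with $B$ bounded on $L^2$. It maps the Sobolev space of
order $-k$ into that of order $k$. Since $k$ is arbitrary, the logarithm
is a $\Psi$DO of order $-1$.

(ii) The symbol (\ref{equ:symbol}) on $X'$ is the lift of the symbol on
$X$, which gives the first assertion. The restriction of $N'$ to the
invariant sections is $N$. Hence, for large $\Re s$,
\[ |G|\,\Tr(AN^{-s})=\sum_{g\in G}\Tr(g\,A'N'^{-s})~.\]
Away from the diagonal, the Schwartz kernel of $A'N'^{-s}$ is smooth and
entire in $s$ \cite{Seeley}. The elements $g\neq1$ have no fixed point,
so their contributions are entire.

(iii) The distribution $\Tr(e^{-itN})$ is multiplied by $c$ under
translation by $T$. It is smooth outside $T\Z$, because there is no other
period, and it has a classical conormal singularity at $t=0$ \cite{D-G}.
Its Fourier coefficients are the multiplicities $\mu(x)$, which therefore
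admit an asymptotic expansion
\[ \mu(x)\sim\sum_{j\geq0}b_j\,x^{d-1-j}~.\]
The $d$-th finite difference of $\mu$ along the progression is an integer
and tends to $0$. So it vanishes for large $x$.
\end{demo}

\end{document}
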